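\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SO}{SO}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\title{A heat kernel approach to Ratner's rigidity in infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Ratner's classification of isomorphisms and joinings of unipotent flows to recurrent hyperbolic manifolds with Gaussian heat kernel bounds. These include the thick, fully degenerate hyperbolic 3-manifolds. Among surfaces with such bounds, the horocycle flow determines the surface if and only if the Brownian motion is recurrent. The main tool is an ergodic theorem in which the heat kernel gives the time that a unipotent orbit spends in a set of finite measure.
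\end{abstract}

\maketitle

\section{Introduction}

\textbf{Historical background.} Let $G$ be the group of orientation preserving isometries of $\HH^n$, $n\ge2$, and fix a one-parameter unipotent subgroup $(u_s)$ of $G$. If $M=\Gamma\bs\HH^n$ is an oriented hyperbolic manifold, right multiplication by $u_s$ defines the \textbf{unipotent flow} on the frame bundle $X=\Gamma\bs G$. For $n=2$ this is the horocycle flow. It preserves the Haar measure $m$, which we normalise so that it projects to the Riemannian volume. The rigidity problem asks whether this measure preserving flow remembers the geometry of $M$.

Let $Y=\Lambda\bs G$ be the quotient by a second discrete subgroup. By a \textbf{joining} we mean a measure on $X\times Y$, invariant under the diagonal action of $(u_s)$, whose projection to $X$ is $m$ and whose projection to $Y$ vanishes on Haar null sets. A joining is \textbf{algebraic} if it is the image of a Haar measure under a map
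$$ \Gamma'\bs G\to X\times Y,\qquad \Gamma' g\mapsto\big(\Gamma g,\ \Lambda g_0\Theta(g)\big). $$
Here $g_0\in G$, $\Theta$ is an automorphism of $G$ fixing every $u_s$, and $\Gamma'$ is a finite index subgroup of $\Gamma$ with $g_0\Theta(\Gamma')g_0^{-1}\subset\Lambda$.

\begin{theorem}[Ratner \cite{R1,R2,R3}]
If $\Gamma$ and $\Lambda$ are lattices, an ergodic joining is either a product of Haar measures or algebraic.
\end{theorem}

In particular, finite volume manifolds with isomorphic unipotent flows are isometric (see also Witte \cite{Wi}). For geometrically finite groups, Flaminio and Spatzier \cite{FS} and Mohammadi and Oh \cite{MO2} obtained analogues for the action of the full horospherical group, with the Burger--Roblin measure in place of $m$. For geometrically infinite groups, the only classification we know of is due to Pan \cite{Pa}. It treats $\ZZ$-covers and $\ZZ^2$-covers of closed surfaces. It rests on the asymptotics of horocycle integrals found by Ledrappier and Sarig \cite{LS} (see also \cite{SS}), which come from a symbolic coding of the closed surface.

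This leaves three questions. The first is whether rigidity holds without periodicity, for instance for degenerate Kleinian groups. The second is what happens for $\ZZ^k$-covers with $k\ge3$. The third concerns one-parameter flows in dimension $n\ge3$. There, as far as we know, even ergodicity has only been established when the Bowen--Margulis--Sullivan measure is finite \cite{MO1,MS}. The ergodicity theorems of \cite{BL,Ka,OP} are about full horospherical groups. \\

\textbf{The strategy and the setting.} Ratner's argument observes two nearby orbits at the moment when they start to separate. In infinite measure an orbit spends a vanishing proportion of its time in any compact set, so there may be nothing to observe at that moment. One needs to know how the rare visits are distributed.

We get this information from the idea that Boulanger \cite{B1} introduced to count orbit points. The Brownian motion of $\HH^n$ is isotropic and escapes at speed $n-1$. A quantity attached to spheres of radius $t$ can therefore be compared with the heat kernel $p$ of $M$ at time $t/(n-1)$, and $p$ can be estimated from the coarse geometry of $M$ alone. We apply this to a horocyclic arc of length $e^t$, which lies close to a sphere of radius $t$.

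We call a complete oriented hyperbolic manifold \textbf{Gaussian} if it has positive injectivity radius and satisfies the doubling property and the Poincar\'e inequality (Subsection \ref{sub:gauss}). We call it \textbf{recurrent} or \textbf{transient} according to its Brownian motion. The following manifolds are Gaussian.
\begin{itemize}
\item Hyperbolic 3-manifolds with finitely generated fundamental group, positive injectivity radius and limit set the whole sphere \cite[Section 5.1]{B1}. They are recurrent.
\item Regular covers of closed manifolds with nilpotent deck group, called \textbf{nilpotent covers} below.
\item Hyperbolic manifolds with positive injectivity radius which are quasi-isometric to $\ZZ^k$, periodic or not. They are recurrent exactly when $k\le2$.
\end{itemize}

\textbf{Description of the results.} The main theorem holds in every dimension and makes no assumption on the second group.

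\begin{theorem}\label{thm:main}
Let $M$ be a recurrent Gaussian manifold and $\Lambda$ any discrete subgroup of $G$. For every ergodic joining on $X\times Y$,
\begin{itemize}
\item either $\Lambda$ is a lattice and the joining is a product of Haar measures;
\item or the joining is algebraic.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:iso}
In the same setting, let $\psi:X\to Y$ be a measurable map which commutes with the unipotent flows and pulls back null sets to null sets. Then $\psi(\Gamma g)=\Lambda g_0\Theta(g)$ almost everywhere, with $g_0$ and $\Theta$ as above. If $\psi$ is an isomorphism, $M$ and $\Lambda\bs\HH^n$ are isometric.
\end{corollary}

The question about $\ZZ^k$-covers has two answers. As long as both surfaces are periodic, Pan's classification extends to every rank and to nilpotent deck groups.

\begin{theorem}\label{thm:nil}
If $M$ and $\Lambda\bs\HH^2$ are nilpotent covers of closed surfaces, recurrent or not, the conclusions of Theorem \ref{thm:main} and Corollary \ref{cor:iso} hold.
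\end{theorem}

If the second surface is arbitrary, recurrence cannot be dispensed with.

\begin{theorem}\label{thm:flex}
Let $M$ be a transient Gaussian surface. There are uncountably many Gaussian surfaces, no two with a common finite cover, whose horocycle flows are isomorphic to that of $M$. Hence a Gaussian surface is determined up to isometry by its horocycle flow if and only if it is recurrent.
\end{theorem}

The link with the heat kernel is the following ergodic theorem, which does not require recurrence. We write $xa_t$ for the geodesic frame flow and fix a point $o\in M$. Functions on $M$ are evaluated at a frame through its base point.

\begin{theorem}\label{thm:erg}
The unipotent flow of a Gaussian manifold is conservative and ergodic. Set
$$ \rho_T(x):=T\ p\Big(o,\ xa_{\log T},\ \frac{\log T}{n-1}\Big). $$
For every $f\in L^1(X)$ and almost every $x$,
$$ \frac1{\rho_T(x)}\int_0^T f(xu_s)\,ds\ \underset{T\to\infty}{\longrightarrow}\ \int_X f\,dm . $$
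Moreover, for almost every $x$ and all $b>0$ one has $\rho_{bT}(x)/\rho_T(x)\to b$.
\end{theorem}

For abelian covers of closed surfaces, this corresponds to the asymptotics of \cite{LS}. The last assertion says that the visits, however rare, are evenly spread over $[0,T]$. This is what Ratner's argument needs.

The Gaussian hypothesis excludes cusps and arbitrarily short closed geodesics. We do not know whether Theorem \ref{thm:main} holds for every recurrent manifold.

Section \ref{sec:heat} collects the heat kernel estimates, and Section \ref{sec:erg} proves Theorem \ref{thm:erg}. Section \ref{sec:join} studies the symmetries of a joining. The remaining statements are proved in Section \ref{sec:proofs}.

\section{Gaussian manifolds and their heat kernels}\label{sec:heat}

\subsection{Basics on the frame bundle}
Put $D=n-1$ and use the half-space model $\RR^D\times(0,\infty)$. The base point of the frame $\Gamma g$ is the image in $M$ of $g\cdot(0,1)$. Let $a_t$ be the dilation by $e^t$ and $A=\{a_t\}$. Let $N\simeq\RR^D$ be the group of horizontal translations, $N^-$ the opposite horospherical group, and $K_0=\SO(D)$ the group of rotations about the vertical axis.

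Up to conjugation by an isometry, $u_s$ is the translation by $se_1$. The centraliser of $(u_s)$ is $Z=N\rtimes\SO(n-2)$. There are elements $v_r\in N^-$ such that $u_s$, $a_t$, $v_r$ are the images of
$$ \begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad \begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad \begin{pmatrix}1&0\\r&1\end{pmatrix} $$
under a homomorphism $\mathrm{SL}_2(\RR)\to G$ whose image commutes with $\SO(n-2)$. In particular $a_tu_sa_{-t}=u_{e^ts}$ and $a_tv_ra_{-t}=v_{e^{-t}r}$.

We use two classical results.

\begin{theorem}[Hopf, see \cite{Aa}]\label{thm:hopf}
Consider a measure preserving flow or map of a $\sigma$-finite space. Let $g$ and $f_0\ge0$ be integrable, and suppose that the ergodic integrals of $f_0$ diverge almost everywhere. Then the system is conservative, and the ratio of the ergodic integrals of $g$ and $f_0$ converges almost everywhere to an invariant function $\bar g$. One has $\int_E\bar gf_0=\int_Eg$ for every invariant set $E$.
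\end{theorem}

\begin{theorem}[Hopf--Tsuji--Sullivan \cite{Su}]\label{thm:hts}
If $M$ is recurrent, almost every geodesic ray returns to some compact set at arbitrarily large times. If $M$ is transient, almost every geodesic ray tends to infinity.
\end{theorem}

\subsection{Doubling property and Poincar\'e inequality}\label{sub:gauss}
Let $V(x,r)$ be the volume of the ball $B(x,r)\subset M$, and $V(r)=V(o,r)$. The letters $c,C$ denote positive constants which may change from line to line.

\begin{definition}
The manifold $M$ satisfies the \textbf{doubling property} and the \textbf{Poincar\'e inequality} if there is $C$ such that, for all $x$, $r$ and all smooth $f$,
$$ V(x,2r)\le C\,V(x,r),\qquad \inf_{b\in\RR}\int_{B(x,r)}|f-b|^2\le Cr^2\int_{B(x,2r)}|\nabla f|^2 . $$
\end{definition}

Among manifolds and graphs of bounded geometry, this pair of conditions is invariant under quasi-isometries \cite{CS}. This is how the examples of the introduction are checked; see \cite[Sections 2.3 and 5.1]{B1}.

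\begin{theorem}[Grigor'yan \cite{Gr}, Saloff-Coste {\cite[Chapter 5]{SC}}]\label{thm:gauss}
On a Gaussian manifold, bounded harmonic functions are constant and
\begin{equation}\label{eq:gauss}
\frac{c}{V(x,\sqrt t)}\,e^{-Cd(x,y)^2/t}\le p(x,y,t)\le\frac{C}{V(x,\sqrt t)}\,e^{-cd(x,y)^2/t}.
\end{equation}
There is also $\alpha>0$ such that, if $d(x,x')+d(y,y')+|t-t'|^{1/2}\le\delta\sqrt t$ with $\delta\le1/2$, then
\begin{equation}\label{eq:holder}
|p(x,y,t)-p(x',y',t')|\le\frac{C\delta^\alpha}{V(x,\sqrt t)} .
\end{equation}
\end{theorem}

From now on $M$ is Gaussian. By doubling, $V$ grows at most polynomially. The injectivity radius is bounded above, since large balls of $\HH^n$ violate doubling. Summing \eqref{eq:gauss} over annuli gives
\begin{equation}\label{eq:tail}
\int_{d(x,y)>R}p(x,y,t)\,dy\le Ce^{-cR^2/t}.
\end{equation}

\subsection{The heat kernel along a typical geodesic}
The drift of the Brownian motion carries \eqref{eq:tail} over to geodesics.

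\begin{lemma}\label{lem:escape}
For almost every $x\in X$, one has $d(o,xa_t)^2/(t\log t)\to0$ as $t\to\infty$.
\end{lemma}

\textbf{Proof.} At time $t/D$, the Brownian motion of $\HH^n$ has a uniform direction and an independent radius. For $t\ge1$ this radius is within $C\sqrt t$ of $t$ with probability at least $1/2$; see \cite{DM}. Hence the proportion of directions at $y\in M$ whose geodesic is outside $B(y,R)$ at time $t$ is at most twice the probability that the Brownian motion is outside $B(y,R-C\sqrt t)$ at time $t/D$. By \eqref{eq:tail}, for every ball $B\subset M$,
\begin{equation}\label{eq:geo}
m\{x\text{ over }B:\ d(x,xa_t)>R\}\le C\vol(B)\,e^{-cR^2/t}.
\end{equation}

Fix $B$, $\epsilon>0$ and $0<\epsilon'<\min(1,c\epsilon)$. Subdivide $[2^k,2^{k+1}]$ by times $t_i$ spaced by $2^{(1-\epsilon')k}$. The frames over $B$ with $d(x,xa_{t_i})^2>\epsilon t_i\log t_i$ for some $i$ have measure $O(2^{(\epsilon'-c\epsilon)k})$.

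For large $k$ the frames $xa_{t_i}$ lie over $B(o,2^{k+2})$. By \eqref{eq:geo} and the invariance of $m$, those $x$ for which $d(xa_{t_i},xa_{t_i+l})>2^{k/2}$, for some $i$ and some integer $1\le l\le2^{(1-\epsilon')k}$, have measure at most
$$ C\,2^k\,V(2^{k+2})\exp(-c2^{\epsilon'k}). $$
Both bounds are summable in $k$. By the Borel--Cantelli lemma, the upper limit of $d(o,xa_t)^2/(t\log t)$ is at most $\epsilon$ almost everywhere. \hfill$\blacksquare$ \\

Write $P_t(x)=p(o,xa_t,t/D)$. The lemma and \eqref{eq:gauss} show that, for almost every $x$,
\begin{equation}\label{eq:lower}
P_t(x)\ge\frac{t^{-o(1)}}{V(\sqrt t)} .
\end{equation}
For such an $x$, \eqref{eq:holder} gives
\begin{equation}\label{eq:flat}
p(y,z,t'/D)=(1+o(1))\,P_t(x)
\end{equation}
uniformly for $y$ in a compact set, $d(z,xa_t)\le t^{1/4}$ and $|t'-t|\le t^{1/4}$. In particular $P_{t+\tau}(x)\sim P_t(x)$ uniformly for bounded $\tau$. This proves the last assertion of Theorem \ref{thm:erg}.

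\section{Unipotent orbits and the heat kernel}\label{sec:erg}

We prove Theorem \ref{thm:erg} first for functions defined on $M$. Ergodicity will then extend it to all of $L^1(X)$.

\subsection{Spherical means}
Let $S_rf(y)$ be the mean of the lift of $f$ over the sphere of radius $r$ about a lift of $y$. Let $\Delta\ge0$ be the Laplacian of $M$. The spectral comparison below is close to the one used in \cite{B2} for averages over balls.

\begin{lemma}\label{lem:sphere}
Let $f\in C_c(M)$ be real. For $r\ge1$,
$$ \|S_rf-e^{-r\Delta/D}f\|_2^2\le\frac{C}{r^2V(\sqrt r)} . $$
Moreover $\langle S_rf,f\rangle=\mathcal C_0(r)+O(e^{-r/4})$ for a smooth function $\mathcal C_0$ satisfying $|\mathcal C_0'|\le C$ and $|\mathcal C_0''(r)|\le Cr^{-2}/V(\sqrt r)$.
\end{lemma}

\textbf{Proof.} Consider the sphere of radius $r$ centred at $(0,e^r)$. Its point $(w,\eta)$ seen from the centre at an angle $\theta$ from the upward vertical satisfies
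\begin{equation}\label{eq:sphere}
\eta=\frac1{\sin^2(\theta/2)+e^{-2r}\cos^2(\theta/2)},\qquad |w|\le e^r\cot(\theta/2).
\end{equation}
For a uniform point of the sphere, $\theta$ has a bounded density on $[0,\pi]$.

On $L^2(M)$, the operator $S_r$ is the function of $\Delta$ given by the spherical function $\lambda\mapsto\Psi_\lambda(r)$. Write $\lambda=\zeta(D-\zeta)$ with $0\le\operatorname{Re}\zeta\le D/2$. Since $\eta^\zeta$ is an eigenfunction on $\HH^n$ with eigenvalue $\lambda$, we have $\Psi_\lambda(r)=e^{-\zeta r}\,\EE[\eta^\zeta]$.

For $\zeta\in[0,1/4]$ put $b(\zeta)=\EE[\sin^{-2\zeta}(\theta/2)]=1+O(\zeta)$. Splitting the expectation at $\theta=e^{-r/2}$ gives, uniformly in this range,
$$ \Psi_\lambda(r)=b(\zeta)e^{-\zeta r}+O(e^{-r/4}). $$
For all other $\lambda$ we have $|\Psi_\lambda(r)|\le Ce^{-r/4}$. Indeed, replacing $\zeta$ by its real part can only increase the modulus. For real $\zeta$ the expression is convex and symmetric about $D/2$, so on $[1/4,D/2]$ it is at most its value at $1/4$.

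For $\zeta\in[0,1/4]$ we have $\lambda/D\le\zeta\le\lambda/D+C\lambda^2$, whence
$$ |b(\zeta)e^{-\zeta r}-e^{-\lambda r/D}|\le Cr^{-1}e^{-\lambda r/2D},\qquad \zeta^2e^{-\zeta r}\le Cr^{-2}e^{-\lambda r/2D}. $$
Let $\mu_f$ be the spectral measure of $f$. By \eqref{eq:gauss},
$$ \int e^{-\tau\lambda}\,d\mu_f=\langle e^{-\tau\Delta}f,f\rangle\le C/V(\sqrt\tau). $$
Both claims follow, with $\mathcal C_0(r)=\int_{\zeta\in[0,1/4]}b(\zeta)e^{-\zeta r}d\mu_f$. Exponentially small terms are absorbed because $V$ grows polynomially. \hfill$\blacksquare$

\subsection{Functions defined on the manifold}
For large $t$ put $T=e^t$, $j=(\log t)^2$ and $r=t-j$. For real $f\in C_c(M)$ and $\phi\in C_c(\RR)$, define on $X$
$$ E_{f,\phi}(x)=\int\phi(\sigma)\Big[f(xu_{T\sigma})-\big(e^{-r\Delta/D}f\big)(xu_{T\sigma}a_r)\Big]d\sigma . $$

\begin{proposition}\label{prop:L2}
There is $C=C(f,\phi)$ such that, for large $t$,
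$$ \|E_{f,\phi}\|_2^2\le\frac{Cj^2}{t^2\,V(\sqrt t)} . $$
\end{proposition}

We postpone the proof and first deduce that, for $f\in C_c(M)$ with $f\ge0$ and almost every $x$,
\begin{equation}\label{eq:base}
\frac1{\rho_T(x)}\int_0^Tf(xu_s)\,ds\longrightarrow\int f\,dm .
\end{equation}

Take $\phi\in C^1_c(\RR)$ and put $E^*(x)=\sup_{0\le\tau\le1}|E_{f,\phi}(xu_{T\tau})|$. The derivative of $E_{f,\phi}(xu_{T\tau})$ in $\tau$ is $-E_{f,\phi'}(xu_{T\tau})$, so
$$ \|E^*\|_2\le\|E_{f,\phi}\|_2+\|E_{f,\phi'}\|_2 . $$
Let $\omega=t^{-1/4}/V(\sqrt t)$ and $B_t=\{|E_{f,\phi}|>\omega\}$. Take any $f_0\ge0$ in $C_c(M)$, and a continuous $\chi\ge0$ of integral $1$ supported in $[0,1]$. By the invariance of $m$ and \eqref{eq:gauss},
\begin{align*}
\int_{B_t}f_0\,dm&=\int_X\int\chi(\sigma)\,(f_0\mathbf 1_{B_t})(xu_{T\sigma})\,d\sigma\,dm(x)
\le\int_{\{E^*>\omega\}}\Big(\frac C{V(\sqrt t)}+|E_{f_0,\chi}|\Big)dm\\
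&\le\frac{C\|E^*\|_2^2}{\omega^2V(\sqrt t)}+\frac{\|E_{f_0,\chi}\|_2\,\|E^*\|_2}{\omega}\le Cj^2t^{-3/2}.
\end{align*}
This is summable over the integers $t$. Hence, for almost every $x$ and all large integers $t$, we have $|E_{f,\phi}(x)|\le\omega$, which is $o(P_t(x))$ by \eqref{eq:lower}.

The frame $xu_{T\sigma}a_r=xa_tu_\sigma a_{-j}$ is within $j+C$ of $xa_t$. So \eqref{eq:flat} applies to the second term of $E_{f,\phi}$, and along the integers $t$,
$$ \frac1{P_t(x)}\int\phi(\sigma)f(xu_{T\sigma})\,d\sigma\longrightarrow\int\phi\ \int f\,dm . $$
Using countably many $\phi$, we see that the positive measures $P_t(x)^{-1}f(xu_{T\sigma})\,d\sigma$ converge vaguely to $(\int f)\,d\sigma$. Their masses on $[0,b]$ then converge uniformly for $b\in[1,e]$. Since $P_{t+\tau}(x)\sim P_t(x)$ uniformly for $\tau\in[0,1]$, we obtain \eqref{eq:base} for all real $T\to\infty$. \\

\textbf{Proof of Proposition \ref{prop:L2}.} By Lemma \ref{lem:sphere} and Minkowski's inequality, we may replace $e^{-r\Delta/D}f$ by $S_rf$. For $y=g\cdot(0,1)\in\HH^n$ put $f_y(x)=f(xg)$. Then
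$$ \langle f_y,f_{y'}\rangle=\mathcal C(y,y'):=\langle S_{d(y,y')}f,f\rangle . $$
Let $y=(T\sigma e_1,1)$, and let $z$ be uniform on the sphere of radius $r$ centred at $(T\sigma e_1,e^r)$. Then $f(xu_{T\sigma})=f_y(x)$ and $S_rf(xu_{T\sigma}a_r)=\EE f_z(x)$. Define $y',z'$ in the same way from $\sigma'$, with $z'$ independent of $z$. The squared norm to be estimated equals
$$ \iint\phi(\sigma)\phi(\sigma')\ \EE\big[\mathcal C(y,y')-\mathcal C(z,y')-\mathcal C(y,z')+\mathcal C(z,z')\big]\,d\sigma\,d\sigma' . $$

Put $\epsilon=e^{-j/4}$, which decays faster than any power of $t$. Let $\theta,\theta'$ be the angles of $z,z'$. As $\mathcal C$ is bounded, the configurations where one of $|\sigma-\sigma'|$, $\theta$, $\theta'$ is less than $\epsilon$ contribute $O(\epsilon)$.

For the other configurations, \eqref{eq:sphere} shows that the heights $\eta,\eta'$ of $z,z'$ lie in $[1,C\epsilon^{-2}]$. It also shows that $z,z'$ are horizontally within $2\epsilon^3T$ of $y,y'$. Put $\ell=2\log(T|\sigma-\sigma'|)=2t+O(j)$. From the formula
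$$ 2\cosh d\big((w,\eta),(w',\eta')\big)=\frac{|w-w'|^2+\eta^2+\eta'^2}{\eta\eta'}, $$
the four distances are, up to $O(\epsilon)$,
$$ \ell,\qquad\ell-\log\eta,\qquad\ell-\log\eta',\qquad\ell-\log\eta-\log\eta' . $$
Up to $O(\epsilon)$, the bracket is therefore a second difference of $\mathcal C_0$, at points larger than $t$ and with steps $O(j)$. Lemma \ref{lem:sphere} bounds it by $Cj^2t^{-2}/V(\sqrt t)$. \hfill$\blacksquare$

\subsection{Ergodicity}
By \eqref{eq:base} and \eqref{eq:lower}, the ergodic integrals of a nonzero $f_0\ge0$ in $C_c(M)$ are $T^{1-o(1)}$ almost everywhere. So the flow is conservative. In view of Theorem \ref{thm:hopf}, the next two lemmas complete the proof of Theorem \ref{thm:erg}.

The first one uses the rotations $K_0$, as in the projection arguments of \cite{MO1,MS}.

\begin{lemma}
A measurable subset of $X$ which is invariant under $(u_s)$ is invariant under $N$, up to null sets.
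\end{lemma}

\textbf{Proof.} We may assume $D\ge2$. Let $f\in C_c^\infty(X)$, and let $\Pi$ be the projection valued measure on $\RR^D$ of the action of $N$ on $L^2(X)$. The Sobolev inequality on $K_0$, applied to $k\mapsto\Pi(B)(k\cdot f)$, gives
$$ \|\Pi(B)f\|_2^2\le\mu(B):=C\sum_i\int_{K_0}\|\Pi(B)(k\cdot f_i)\|_2^2\,dk $$
for every Borel set $B$, where the $f_i$ are finitely many derivatives of $f$. The measure $\mu$ is finite and rotation invariant.

Let $w\in N$ and $g=f(\cdot\,w)-f$. The mean of $\min(1,|T\xi_1|^{-2})$ over a sphere of radius $R$ in $\RR^D$ is at most $C/(TR)$. Therefore
$$ \Big\|\frac1T\int_0^Tg(\cdot\,u_s)\,ds\Big\|_2^2\le C\int\min(1,|\xi|^2)\min(1,|T\xi_1|^{-2})\,d\mu(\xi)\le\frac CT . $$
By the Borel--Cantelli lemma, the ergodic integrals of $g$ are almost everywhere $O(T^{3/4})$ along $T=e^k$. Thus $\bar g=0$ in Theorem \ref{thm:hopf}, and $\int_Eg\,dm=0$ for every invariant set $E$. Since $f$ and $w$ are arbitrary, $E$ is $N$-invariant. \hfill$\blacksquare$ \\

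The second one is a blow-up argument, of the kind used for invariant line fields in \cite{Su,Mc} and for horospherical measures in \cite{LL}.

\begin{lemma}
The action of $N$ on $X$ is ergodic.
\end{lemma}

\textbf{Proof.} Let $b$ be a bounded measurable function on $G$, invariant under $\Gamma$ on the left and under $N$ on the right. Put $b_{g,t}(h)=b(ga_tha_{-t})$. Almost every $h$ can be written $h=w^-lw$ with $w^-\in N^-$, $l\in K_0A$ and $w\in N$. Then $b_{g,t}(h)=b(g\,a_tw^-a_{-t}\,l)$, and $a_tw^-a_{-t}\to e$ as $t\to\infty$. Translations are continuous in $L^1_{loc}$. So there is a sequence $t_k\to\infty$ along which, for almost every $g$, the function $b_{g,t_k}$ converges in $L^1_{loc}(G)$ to $b_g(w^-lw):=b(gl)$.

The function $b_{g,t}$ is left invariant under $(ga_t)^{-1}\Gamma ga_t$. The injectivity radius of $M$ is bounded above and below. Along a subsequence, these groups therefore converge geometrically to a discrete group $\Gamma_\infty$ whose quotient obeys the same bounds. Such a group fixes no point at infinity, since an elementary group has unbounded injectivity radius.

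The left stabiliser of $b_g$ contains $N^-$ and $\Gamma_\infty$. It thus contains two distinct horospherical subgroups, and these generate $G$. So $b_g$ is constant for almost every $g$, which means that $b$ is right invariant under $K_0AN$. Now $b$ is a $\Gamma$-invariant function on the sphere at infinity. Its Poisson integral is a bounded harmonic function on $M$, so $b$ is constant by Theorem \ref{thm:gauss}. \hfill$\blacksquare$

\section{Joinings and their symmetries}\label{sec:join}

In this section $M$ is Gaussian, possibly transient, and $\nu$ is an ergodic joining on $X\times Y$. We write $\nu=\int\nu_x\,dm(x)$, where the $\nu_x$ are probability measures on $Y$. Let $L$ be the closed subgroup of $G\times G$ preserving $\nu$.

The shearing and renormalisation arguments that follow are Ratner's \cite{R1,R2}. Theorem \ref{thm:erg} takes the place of Birkhoff's theorem, much as the window estimates do in \cite{MO2,Pa}.

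\subsection{Shearing}
For $z=(x,y)\in X\times Y$, define a measure on $(0,\infty)\times X\times Y$ by
$$ \Xi_{z,T}(\Phi)=\frac1{\rho_T(x)}\int_0^\infty\Phi(s/T,zu_s)\,ds . $$
Apply Theorem \ref{thm:hopf} to $\nu$, with a denominator depending only on $x$, and use both limits of Theorem \ref{thm:erg}. This shows that $\Xi_{z,T}\to\mathrm{Leb}\otimes\nu$ vaguely for almost every $z$. We call a compact set $\Omega\subset X\times Y$ \textbf{uniform} if this convergence is uniform on $\Omega$.

\begin{lemma}\label{lem:drift}
Let $z_k$ and $z_kg_k$ belong to a uniform set, with $g_k\in G\times G$, and let $T_k\to\infty$. Let $\beta_k:[0,1]\to\RR$ converge in $C^1$ to $\sigma\mapsto b\sigma$, where $b>0$. Suppose that
$$ q_k(\sigma):=u_{-T_k\beta_k(\sigma)}\,g_k\,u_{T_k\sigma} $$
converges uniformly on $[0,1]$ to $q(\sigma)$. Then $q(\sigma)\in L$ for all $\sigma$.
\end{lemma}

\textbf{Proof.} Let $\Phi\in C_c((0,1)\times X\times Y)$. Let $c_k$ be the ratio of the normalising factors $\rho_{T_k}$ of $z_kg_k$ and of $z_k$. Since $z_kg_ku_{T_k\sigma}=z_ku_{T_k\beta_k(\sigma)}q_k(\sigma)$, a change of variables gives
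$$ c_k\,\Xi_{z_kg_k,T_k}(\Phi)=\Xi_{z_k,T_k}(\Phi_k),\qquad \Phi_k(\beta_k(\sigma),z):=\frac{\Phi(\sigma,zq_k(\sigma))}{\beta_k'(\sigma)} . $$
The $\Phi_k$ converge uniformly, with supports in a fixed compact set. So the right side tends to $\iint\Phi(\sigma,zq(\sigma))\,d\nu\,d\sigma$, while $\Xi_{z_kg_k,T_k}(\Phi)$ tends to $\iint\Phi\,d\nu\,d\sigma$.

Choosing $\Phi$ with nonzero integral shows that $c_k$ has a finite limit $c_\infty$. As $\Phi$ is arbitrary and $q$ is continuous, the translate of $\nu$ by $q(\sigma)$ is $c_\infty\nu$ for every $\sigma$. Projecting to $X$ gives $c_\infty=1$. \hfill$\blacksquare$

\begin{lemma}\label{lem:product}
If $L$ contains $(e,w)$ for some $w\in N\setminus\{e\}$, then $\Lambda$ is a lattice and $\nu$ is a product of Haar measures.
\end{lemma}

\textbf{Proof.} Let $B\subset X$ have finite positive measure. The measure $\int_B\nu_x\,dm$ on $Y$ is finite, absolutely continuous and $w$-invariant. The square root of its density is a vector of $L^2(Y)$ fixed by the unbounded group generated by $w$. By the Howe--Moore theorem \cite{HM} it is fixed by $G$. So $Y$ has finite volume and, $B$ being arbitrary, almost every $\nu_x$ is its Haar probability. \hfill$\blacksquare$ \\

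\emph{For the rest of the section we assume that $L$ contains no such element.} Decompose the Lie algebra as $\mathfrak g=\mathfrak n^-\oplus\mathfrak g_0\oplus\mathfrak n$, where $\Ad(a_t)$ acts by $e^{-t}$, $1$ and $e^t$ respectively. Let $W_-$ be the component of $W\in\mathfrak g$ in $\mathfrak n^-$.

\begin{proposition}\label{prop:close}
For every uniform set $\Omega$ there is $\epsilon>0$ with the following property. Suppose that $(x,y)$ and $(xh,\,yh\exp W)$ belong to $\Omega$, with $|W|<\epsilon$ and $h$ within $\epsilon$ of the identity.
\begin{enumerate}
\item If $h\in AZ$, then $\exp W\in Z$ and $(h,h\exp W)\in L$.
\item If $h=v_r$, then $|W_-|\le r^2/\epsilon$.
\end{enumerate}
\end{proposition}

\textbf{Proof.} Let $\mathsf u$ generate $(u_s)$. Then
$$ \Ad(u_{-s})W=W-s\ad_{\mathsf u}W+\tfrac12s^2\ad_{\mathsf u}^2W . $$
If $\ad_{\mathsf u}W\ne0$, put $T(W)=1/\max(|\ad_{\mathsf u}W|,|\ad_{\mathsf u}^2W|^{1/2})$. The map $\ad_{\mathsf u}^2$ vanishes on $\mathfrak g_0\oplus\mathfrak n$ and is an isomorphism from $\mathfrak n^-$ to $\mathfrak n$. Hence $|W_-|\le C\,T(W)^{-2}$.

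Let $W_k\to0$ with $\ad_{\mathsf u}W_k\ne0$, so that $T_k=T(W_k)\to\infty$. Along a subsequence, $\Ad(u_{-T_k\sigma})W_k$ converges to a nonzero polynomial $Q(\sigma)$. It takes values in $\mathfrak n$ because $T_k(W_k)_-\to0$.

(1) Suppose that $\exp W\in Z$ fails for arbitrarily small $\epsilon$. We get $W_k$ as above and $h_k\to e$ in $AZ$. We have $h_ku_s=u_{b_ks}h_k$ with $b_k\to1$. Lemma \ref{lem:drift}, with $\beta_k(\sigma)=b_k\sigma$, gives $(e,\exp Q(\sigma))\in L$, contrary to our assumption. So $\exp W\in Z$ when $\epsilon$ is small.

The element $g=(h,h\exp W)$ then satisfies $u_{-bs}gu_s=g$ for some $b>0$ and all $s$. The lemma, applied to a constant pair of points, gives $g\in L$.

(2) If this fails, we get $W_k$ as above and $r_k\to0$ with $r_k^2/|(W_k)_-|\to0$. Hence $r_kT_k\to0$. Now
$$ v_ru_s=u_{s/(1+rs)}\begin{pmatrix}(1+rs)^{-1}&0\\ r&1+rs\end{pmatrix}. $$
For $r=r_k$ and $s=T_k\sigma$, the last matrix tends to the identity uniformly in $\sigma\in[0,1]$. Lemma \ref{lem:drift}, with $\beta_k(\sigma)=\sigma/(1+r_kT_k\sigma)$, gives the same contradiction. \hfill$\blacksquare$

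\subsection{Invariance under the normaliser}
Equip $Y$ with the metric induced by a left invariant Riemannian metric on $G$. Let $\dist$ be the associated Prokhorov distance between probability measures. Let $m_0=f_0m$ be the probability measure on $X$ with $f_0$ proportional to $e^{-d(o,\cdot)}$.

A compact set $F\subset X$ is \textbf{$\delta$-good} if
\begin{itemize}
\item $m_0(F)>1-\delta$ and $x\mapsto\nu_x$ is continuous on $F$;
\item there is a uniform set $\Omega$ with $\nu_x\{y:(x,y)\in\Omega\}>1-\delta$ for all $x\in F$.
\end{itemize}
Such sets exist for every $\delta>0$, by the theorems of Egorov and Lusin. Strassen's coupling characterisation of the Prokhorov distance gives the following.

\medskip
$(*)$ \emph{Given $\epsilon>0$, if $x,x'\in F$ are close enough, there is a coupling $(y,y')$ of $\nu_x$ and $\nu_{x'}$ such that, with probability at least $1-3\delta$, both $(x,y)$ and $(x',y')$ lie in $\Omega$ and $d(y,y')<\epsilon$.}

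\begin{proposition}\label{prop:norm}
The first projection of the Lie algebra of $L$ contains $\mathfrak n$. After translating $\nu$ by an element of $\{e\}\times N$, the group $L$ contains $(a_t,a_tk_t)$ for all $t$, where $(k_t)$ is a one-parameter subgroup of $\SO(n-2)$.
\end{proposition}

\textbf{Proof.} Let $F$ be $\frac14$-good. For $h\in AZ$ close to the identity there is $x\in F$ with $xh\in F$. By $(*)$ and Proposition \ref{prop:close}(1), $(h,hg)\in L$ for some $g\in Z$.

The elements of $L$ of this form, with $h\in AZ$ and $g\in Z$, make up a closed subgroup. Its first projection to $AZ$ has open image, so it is onto at the level of Lie algebras. This proves the first claim.

It also shows that the Lie algebra of $L$ contains $(\mathsf a,\mathsf a+R+W)$, where $\mathsf a$ generates $(a_t)$, $R\in\mathfrak{so}(n-2)$ and $W\in\mathfrak n$. On $\mathfrak n$, the map $\ad_{\mathsf a+R}$ is the identity plus a skew-symmetric map, so it is invertible. Hence $\mathsf a+R+W$ is conjugate to $\mathsf a+R$ by an element of $N$. \hfill$\blacksquare$ \\

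The translated measure is again an ergodic joining satisfying our standing assumption. It is algebraic if and only if $\nu$ is. We replace $\nu$ by it. On an $a_1$-invariant set of full measure we then have $\nu_{xa_t}=\nu_xa_tk_t$ for all integers $t$. Good sets are chosen inside this set from now on.

\subsection{The opposite unipotent flow}

\begin{proposition}\label{prop:opp}
Let $F$ be $\delta$-good and $R>0$. There is $t_0$ such that, for every integer $t\ge t_0$, every $|r|\le R$ and every $x\in X$,
$$ xa_{-t}\in F\ \text{ and }\ xv_ra_{-t}\in F\quad\Longrightarrow\quad\dist(\nu_{xv_r},\nu_xv_r)\le3\delta . $$
\end{proposition}

\textbf{Proof.} We have $x'=xa_{-t}\in F$ and $xv_ra_{-t}=x'v_{e^{-t}r}\in F$. Couple the fibre measures of these two frames by $(*)$. With probability at least $1-3\delta$, the coupled points satisfy $y'=yv_{e^{-t}r}\exp W$, where $|W|=o(1)$ uniformly as $t\to\infty$. By Proposition \ref{prop:close}(2), we also have $|W_-|=O(e^{-2t})$. Then
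$$ y'a_tk_t=(ya_tk_t)\,v_r\exp W',\qquad W'=\Ad(a_tk_t)^{-1}W, $$
and $|W'|\le C(|W|+e^t|W_-|)=o(1)$. Finally, $(ya_tk_t,\,y'a_tk_t)$ is a coupling of $\nu_x$ and $\nu_{xv_r}$. \hfill$\blacksquare$

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:nil} and \ref{thm:flex}}\label{sec:proofs}

Lemma \ref{lem:product} settles the first alternative in Theorems \ref{thm:main} and \ref{thm:nil}. In the next two subsections we therefore keep the assumption and the normalisation of Section \ref{sec:join}.

\subsection{The recurrent case}

\begin{lemma}\label{lem:V}
If $M$ is recurrent, then $(v_r,v_r)\in L$ for all $r$.
\end{lemma}

\textbf{Proof.} Fix $r$ and a $\delta$-good set $F$. Let $X_F$ be the set of $x$ such that, for all $k$,
$$ \sum_{t=0}^k(f_0\mathbf 1_{X\setminus F})(xa_{-t})\le\frac13\sum_{t=0}^kf_0(xa_{-t}). $$
Hopf's maximal inequality gives $m_0(X\setminus X_F)\le3\delta$. So both $x$ and $xv_r$ lie in $X_F$, except on a set of $m_0$-measure $O(\delta)$.

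For almost every such $x$, the series $\sum_tf_0(xa_{-t})$ diverges by Theorem \ref{thm:hts}. Moreover $f_0(xv_ra_{-t})/f_0(xa_{-t})\to1$. Hence there are infinitely many $t$ for which $xa_{-t}$ and $xv_ra_{-t}$ both lie in $F$. Proposition \ref{prop:opp} gives $\dist(\nu_{xv_r},\nu_xv_r)\le3\delta$. Let $\delta\to0$. \hfill$\blacksquare$ \\

\textbf{Proof of Theorem \ref{thm:main}.} The groups $N$ and $(v_r)$ generate $G$. By Proposition \ref{prop:norm} and Lemma \ref{lem:V}, the Lie algebra $\mathfrak l$ of $L$ projects onto the first factor. Since $\mathfrak g$ is simple, Levi's theorem shows that $\mathfrak l$ contains the graph of a homomorphism $\Theta:\mathfrak g\to\mathfrak g$, which is either zero or an automorphism.

We know that $(\mathsf u,\mathsf u)\in\mathfrak l$ and $(0,\mathsf u)\notin\mathfrak l$. So $\Theta$ is an automorphism. It follows that $\{W:(0,W)\in\mathfrak l\}$ is a proper ideal of $\mathfrak g$, hence zero. Thus $\mathfrak l$ is the graph of $\Theta$, and $\Theta(\mathsf u)=\mathsf u$. As $G$ is connected with trivial centre, $\Theta$ integrates to an automorphism of $G$.

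The group $L\cap(\{e\}\times G)$ is now discrete. By Proposition \ref{prop:close}(1) with $h=e$, a uniform set has finite fibres over $X$. So $\nu_x$ has an atom for a set of $x$ of positive measure.

By invariance under the graph of $\Theta$, the measure $\nu_{\Gamma g}\,\Theta(g)^{-1}$ is almost everywhere equal to a fixed probability measure on $Y$, which is $\Theta(\Gamma)$-invariant. This measure has an atom $\Lambda g_0$, whose $\Theta(\Gamma)$-orbit must be finite. The invariant set $\{(\Gamma g,\Lambda g_0\Theta(g)):g\in G\}$ has positive measure, so it carries $\nu$. Thus $\nu$ is algebraic, $\Gamma'$ being the stabiliser of the atom. \hfill$\blacksquare$ \\

\textbf{Proof of Corollary \ref{cor:iso}.} By Theorem \ref{thm:erg}, the image of $m$ on the graph of $\psi$ is an ergodic joining. Its fibre measures are Dirac masses, so it is algebraic with $\Gamma'=\Gamma$. If $\psi$ is an isomorphism, then $g_0\Theta(\Gamma)g_0^{-1}=\Lambda$. Every automorphism of $G$ is the conjugation by an isometry of $\HH^n$, so the two quotients are isometric. \hfill$\blacksquare$

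\subsection{The case of nilpotent covers}
Here $n=2$. The groups $\Gamma$ and $\Lambda$ are normal in closed surface groups $\Gamma_0$ and $\Lambda_0$, with nilpotent quotients. Geodesics need not return, but Proposition \ref{prop:opp} still says that $\nu$ is almost $G$-invariant far along them. Deck transformations will bring this information back to a compact set. \\

\textbf{Proof of Theorem \ref{thm:nil}.} In this dimension $Z=N=\{u_s\}$ and $k_t=e$. By Proposition \ref{prop:close}(1), uniform sets have finite fibres. The invariant function $\nu_x(\{y\})$ is therefore a positive constant $1/k$, and $\nu_x$ is uniform on $k$ points.

Since $\nu$ is invariant under the diagonal action of $AN$, we may take $\nu_{\Gamma g}=\kappa(g\cdot\infty)\,g$, for a measurable family $\kappa$ of measures on $Y$ indexed by the circle at infinity.

\medskip
\emph{Step 1: asymptotic invariance.} Choose $2^{-i}$-good sets $F_i$. For almost every $x$ and all large $i$, the frame $x$ lies in $F_i$ and $0$ is a density point of $\{r:xv_r\in F_i\}$. Apply Proposition \ref{prop:opp} at $xa_t$. As the integer $t$ tends to infinity, $\dist(\nu_{xa_tv_r},\nu_{xa_t}v_r)\to0$ locally in measure in $r$. Almost every $h\in G$ lies in some $v_rAN$, so
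$$ \dist(\nu_{xa_th},\nu_{xa_t}h)\to0\quad\text{locally in measure in }h\in G. $$
Write $x=\Gamma g$, $\xi=g\cdot\infty$ and $ga_t=\gamma_th_t$, with $\gamma_t\in\Gamma_0$ and $h_t$ bounded. The above becomes $\dist(\nu_{\Gamma\gamma_th},\kappa(\xi)\gamma_th)\to0$ locally in measure. For $\gamma\in\Gamma$, normality gives $\Gamma\gamma_t\gamma h=\Gamma\gamma_th$. Therefore
\begin{equation}\label{eq:almost}
\dist\big(\kappa(\xi)\gamma_t\gamma,\ \kappa(\xi)\gamma_t\big)\to0\qquad\text{for every }\gamma\in\Gamma .
\end{equation}

\medskip
\emph{Step 2: finite orbits.} Denote by $y\mapsto\bar y$ the projection from $Y$ to the compact space $Y_0=\Lambda_0\bs G$. Let $\mathcal A\subset Y_0$ be the set of points whose $\Gamma$-orbit has at most $k$ elements. It is $\Gamma_0$-invariant.

It is also finite. Indeed, $\Gamma$ contains two hyperbolic elements with distinct axes, and their $k!$-th powers fix $\mathcal A$ pointwise. If $\bar y$ and $\bar yw$ are both fixed by these powers and $w$ is small, then $w$ commutes with both, so $w=e$.

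By \eqref{eq:almost}, every limit of the projections of $\kappa(\xi)\gamma_t$ to $Y_0$ is carried by $\mathcal A$. So $d(\bar y\gamma_t,\mathcal A)\to0$ for each atom $y$ of $\kappa(\xi)$. The elements $\gamma_t^{-1}\gamma_{t+1}$ lie in a finite set. For large $t$, they thus send the point of $\mathcal A$ nearest to $\bar y\gamma_t$ to the one nearest to $\bar y\gamma_{t+1}$. Hence there is $y^*\in\mathcal A$ with $d(\bar y\gamma_t,y^*\gamma_t)\to0$, that is, $d(\bar yga_t,y^*ga_t)\to0$. In the compact space $Y_0$, this means that $\bar yg\in y^*gN$.

Consider the closed set
$$ \mathcal O=\{(\Gamma g,yg):\ g\in G,\ y\in Y,\ \bar y\in\mathcal A\}. $$
We have shown that the function $z\mapsto\min\{|s|:z\in\mathcal O\cdot(e,u_s)\}$ is finite $\nu$-almost everywhere. It is invariant under the unipotent flow, so it is constant. It is multiplied by $e^{-t}$ under $(a_t,a_t)\in L$, so it vanishes. Thus $\mathcal O$ carries $\nu$.

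\medskip
\emph{Step 3: conclusion.} The set $\mathcal O$ is a countable union of orbits of the diagonal subgroup $G$. By ergodicity one of them carries $\nu$, say the orbit of $(\Gamma,\Lambda g_0)$, where $\Lambda_0g_0\in\mathcal A$. It is identified with $\Gamma'\bs G$, where $\Gamma'=\Gamma\cap g_0^{-1}\Lambda g_0$.

As $\mathcal A$ is finite, $\Gamma_1=\Gamma_0\cap g_0^{-1}\Lambda_0g_0$ has finite index in $\Gamma_0$. Moreover $\Gamma'$ is the kernel of the natural homomorphism $\Gamma_1\to\Gamma_0/\Gamma\times\Lambda_0/\Lambda$. So $\Gamma'\bs\HH^2$ is a nilpotent cover, and its horocycle flow is ergodic by Theorem \ref{thm:erg}.

The measure $\nu$ projects to $m$ under the covering $\Gamma'\bs G\to X$. It is therefore absolutely continuous, and by ergodicity it is a Haar measure. Since its fibre measures are finite, so is the index of $\Gamma'$ in $\Gamma$. Hence $\nu$ is algebraic. The statement about maps follows as for Corollary \ref{cor:iso}. \hfill$\blacksquare$

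\subsection{The transient case}
The following construction imitates the wave operators of scattering theory. Transience plays a similar role in the failure of Mostow rigidity for Fuchsian groups found by Astala and Zinsmeister \cite{AZ}.

\begin{proposition}\label{prop:wave}
Let $M$ and $M'$ be transient hyperbolic manifolds. Suppose that there are compact sets $K$, $K'$ and an orientation preserving isometry $\iota:M\setminus K\to M'\setminus K'$. Then the unipotent flows of $M$ and $M'$ are conjugate by a measure preserving isomorphism.
\end{proposition}

\textbf{Proof.} Let $X_t$ be the set of frames $x$ such that $xa_{t'}$ lies over $M\setminus K$ for all $t'\ge t$. These sets increase with $t$, and their union has full measure by Theorem \ref{thm:hts}. For $x\in X_t$ put
$$ \psi(x)=\iota(xa_t)\,a_{-t}. $$
This does not depend on $t$. It is a measure preserving bijection from $X_t$ to the analogous set for $M'$. So $\psi$ is an isomorphism of measure spaces.

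Suppose that the ray of $x$ tends to infinity, and fix $s$. For large $t$, the short horocyclic arc from $xa_t$ to $xu_sa_t=xa_tu_{e^{-t}s}$ avoids $K$. Hence
$$ \psi(xu_s)=\iota(xa_t)\,u_{e^{-t}s}\,a_{-t}=\psi(x)u_s . $$
\hfill$\blacksquare$ \\

\textbf{Proof of Theorem \ref{thm:flex}.} The injectivity radius of $M$ is bounded above and below. So $M$ contains a simple closed geodesic $\alpha$. Its limit set is the whole circle, so some closed geodesic $\beta$ crosses $\alpha$.

Cut $M$ along $\alpha$ and reglue with a twist of length $\tau$, obtaining a surface $M_\tau$. It is bi-Lipschitz to $M$, hence Gaussian and transient. It is isometric to $M$ away from $\alpha$. By Proposition \ref{prop:wave}, all the $M_\tau$ have isomorphic horocycle flows.

The geodesic length of $\beta$ in $M_\tau$ is continuous in $\tau$ and tends to infinity with $\tau$. It thus takes uncountably many values. On the other hand, a closed geodesic of a surface sharing a finite cover with $M_{\tau_0}$ has length a rational multiple of one of the countably many lengths of $M_{\tau_0}$. So the $M_\tau$ fall into uncountably many commensurability classes.

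The last assertion of the theorem follows from this and Corollary \ref{cor:iso}. \hfill$\blacksquare$

\begin{remark}
Corollary \ref{cor:iso} fails without recurrence in every dimension. By \cite{Lu}, there is a closed hyperbolic $n$-manifold $M_0$ whose fundamental group maps onto the free group of rank $3$. Let $M$ be the cover given by the action of that free group on $\ZZ^3$. Let $M'$ be given by the action obtained by inserting one extra point in an orbit of the first generator, this point being fixed by the other two.

The two covers are transient, Gaussian, and agree outside compact sets. The resulting map $\psi$ commutes with the projections to the frame bundle of $M_0$. If it were algebraic, it would be an isomorphism of coverings. This is impossible, since $M$ is a regular cover and $M'$ is not.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Aa} J. Aaronson, \emph{An introduction to infinite ergodic theory}, Amer. Math. Soc., 1997.
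\bibitem{AZ} K. Astala and M. Zinsmeister, Mostow rigidity and Fuchsian groups, \emph{C. R. Acad. Sci. Paris} 311 (1990).
\bibitem{BL} M. Babillot and F. Ledrappier, Geodesic paths and horocycle flow on abelian covers, in \emph{Lie groups and ergodic theory (Mumbai, 1996)}, Tata Inst. Fund. Res., 1998.
\bibitem{B1} A. Boulanger, A stochastic approach to counting problems, arXiv:1811.02899.
\bibitem{B2} A. Boulanger, Orbital functions and heat kernels of Kleinian groups, arXiv:1902.06580.
\bibitem{CS} T. Coulhon and L. Saloff-Coste, Vari\'et\'es riemanniennes isom\'etriques \`a l'infini, \emph{Rev. Mat. Iberoamericana} 11 (1995).
\bibitem{DM} E. B. Davies and N. Mandouvalos, Heat kernel bounds on hyperbolic space and Kleinian groups, \emph{Proc. London Math. Soc.} 57 (1988).
\bibitem{FS} L. Flaminio and R. Spatzier, Geometrically finite groups, Patterson--Sullivan measures and Ratner's rigidity theorem, \emph{Invent. Math.} 99 (1990).
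\bibitem{Gr} A. Grigor'yan, The heat equation on noncompact Riemannian manifolds, \emph{Mat. Sb.} 182 (1991).
\bibitem{HM} R. Howe and C. Moore, Asymptotic properties of unitary representations, \emph{J. Funct. Anal.} 32 (1979).
\bibitem{Ka} V. Kaimanovich, Ergodic properties of the horocycle flow and classification of Fuchsian groups, \emph{J. Dynam. Control Systems} 6 (2000).
\bibitem{LL} O. Landesberg and E. Lindenstrauss, On Radon measures invariant under horospherical flows on geometrically infinite quotients, \emph{Int. Math. Res. Not.} (2022).
\bibitem{LS} F. Ledrappier and O. Sarig, Unique ergodicity for non-uniquely ergodic horocycle flows, \emph{Discrete Contin. Dyn. Syst.} 16 (2006).
\bibitem{Lu} A. Lubotzky, Free quotients and the first Betti number of some hyperbolic manifolds, \emph{Transform. Groups} 1 (1996).
\bibitem{MS} F. Maucourant and B. Schapira, On topological and measurable dynamics of unipotent frame flows for hyperbolic manifolds, \emph{Duke Math. J.} 168 (2019).
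\bibitem{Mc} C. McMullen, \emph{Renormalization and 3-manifolds which fiber over the circle}, Princeton Univ. Press, 1996.
\bibitem{MO1} A. Mohammadi and H. Oh, Ergodicity of unipotent flows and Kleinian groups, \emph{J. Amer. Math. Soc.} 28 (2015).
\bibitem{MO2} A. Mohammadi and H. Oh, Classification of joinings for Kleinian groups, \emph{Duke Math. J.} 165 (2016).
\bibitem{OP} H. Oh and W. Pan, Local mixing and invariant measures for horospherical subgroups on abelian covers, \emph{Int. Math. Res. Not.} (2019).
\bibitem{Pa} W. Pan, Joining measures for horocycle flows on abelian covers, \emph{J. Mod. Dyn.} 12 (2018).
\bibitem{R1} M. Ratner, Rigidity of horocycle flows, \emph{Ann. of Math.} 115 (1982).
\bibitem{R2} M. Ratner, Horocycle flows, joinings and rigidity of products, \emph{Ann. of Math.} 118 (1983).
\bibitem{R3} M. Ratner, On Raghunathan's measure conjecture, \emph{Ann. of Math.} 134 (1991).
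\bibitem{SC} L. Saloff-Coste, \emph{Aspects of Sobolev-type inequalities}, Cambridge Univ. Press, 2002.
\bibitem{SS} O. Sarig and B. Schapira, The generic points for the horocycle flow on a class of hyperbolic surfaces with infinite genus, \emph{Int. Math. Res. Not.} (2008).
\bibitem{Su} D. Sullivan, On the ergodic theory at infinity of an arbitrary discrete group of hyperbolic motions, in \emph{Riemann surfaces and related topics}, Ann. of Math. Stud. 97, 1981.
\bibitem{Wi} D. Witte, Rigidity of some translations on homogeneous spaces, \emph{Invent. Math.} 81 (1985).
\end{thebibliography}

\end{document}
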